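\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\title[A Weyl node in a random magnetic field]{The Density of States of a Weyl Node in a Random Magnetic Field}
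\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Weyl operator with a stationary Gaussian vector potential and no scalar potential.
We show that, at every nonzero disorder strength, the number of states per unit volume with energy in $[-\eps,\eps]$ is bounded above and below by constant multiples of $\eps$, so that the model has no semimetal phase.
Magnetic disorder is not monotone, and this difficulty is overcome by averaging along a localized gradient of the Chern--Simons functional.
\end{abstract}

\maketitle

\section{Introduction}

The Weyl operator $-i\sigma\cdot\nabla$ on $\R^3$ is the basic model of a semimetal.
Two bands touch at one point, the node, and the density of states vanishes there to second order.
Whether it still vanishes in the presence of disorder is a question that goes back to Fradkin~\cite{Fr}.
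Perturbation theory predicts that it does, up to a critical disorder strength at which the system becomes a metal.
Rare regions of strong disorder are invisible to that theory, however, and may fill in the node.
A recent account of the subject is~\cite{Rev}.

Most work has dealt with random scalar potentials.
Nandkishore--Huse--Sondhi~\cite{NHS} argued that rare regions make the density of states at the node positive, and Buchhold--Diehl--Altland~\cite{BDA} argued that they do not.
Further evidence for positivity is given in~\cite{PHD,ZS,Wi}.
A scalar potential has the advantage that raising it moves all eigenvalues in the same direction.
This is the source of the classical upper and lower bounds on the density of states of the Anderson model, see~\cite{We,HM}.

For a random vector potential there is no such order.
The Weyl operator with this kind of disorder was studied by Sbierski--Decker--Brouwer~\cite{SDB}.
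From renormalization group equations and numerics they found, for a vector potential with three random components, a semimetal at weak disorder and a transition to a metal at a finite strength.
It has remained open, to our knowledge, whether the density of states at the node really vanishes at weak disorder, and even whether it is finite.
The closest rigorous results concern magnetic Schr\"odinger operators.
Hislop--Klopp~\cite{HK} and Ghribi--Hislop--Klopp~\cite{GHK} proved Wegner estimates at energies outside the unperturbed spectrum.
Erd\H{o}s--Hasler~\cite{EH} proved one at all energies in the plane, for fields with a positive lower bound, with a high power of the volume on the right hand side.
These are upper bounds only, and they do not apply at a node.
Here we answer both questions for Gaussian fields.

Let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices.
For a vector potential $A\colon\R^3\to\R^3$ put
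\[
 \pi_A=-i\nabla-A,\qquad D_A=\sigma\cdot\pi_A \ \text{ on } L^2(\R^3,\C^2),\qquad B=\curl A.
\]
We take for $A$ a centered stationary Gaussian field with covariance
\[
 \E\,A_i(x)A_j(x')=\int_{\R^3}e^{ik\cdot(x-x')}M_{ij}(k)\dd k .
\]
The spectral density $M(k)=\overline{M(-k)}$ is a continuous function with values in the positive definite Hermitian matrices.
We assume that there is an integer $p\ge1$ such that for every sufficiently small $\delta>0$ one can find $K=K(\delta)\ge1$ with
\begin{equation}\label{H}
 \int_{|k|>K}|k|^4\tr M(k)\dd k\le\delta^2,
 \qquad M(k)\ge\delta^p\quad\text{for }|k|\le K+2 .
\end{equation}
This says that $M$ decays at a reasonably regular rate.
For every disorder strength $W>0$ it holds for $M=W^2e^{-|k|^2}$, which is the usual Gaussian correlator, for $M=W^2e^{-|k|}$, and for $M=W^2(1+|k|^2)^{-s/2}$ with $s>7$.
It also holds for any $M$ comparable to one of these, so that anisotropic and helical fields are allowed.

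With $Q=[-\frac12,\frac12]^3$, the density of states measure is
\[
 \nu(I)=\E\tr\big(\one_Q\,\one_I(D_A)\,\one_Q\big).
\]
Without disorder, $\nu([-\eps,\eps])=\eps^3/3\pi^2$.
Our first result is a Wegner estimate at the node.

\begin{thm}\label{thm:upper}
Assume~\eqref{H}. There is $C<\infty$ such that $\nu([-\eps,\eps])\le C\eps$ for $0<\eps\le1$.
\end{thm}

The main result is that this order is attained, however weak the disorder.

\begin{thm}\label{thm:lower}
Assume~\eqref{H}. There is $c>0$ such that $\nu([-\eps,\eps])\ge c\,\eps$ for $0<\eps\le1$.
\end{thm}

Thus the density of states at the node is positive and finite for all $W>0$, and it cannot be the order parameter of a phase transition.
The theorems also determine the order of the integrated density of states of the Pauli operator $D_A^2$ at the bottom of its spectrum.
It lies between $c\sqrt E$ and $C\sqrt E$, whereas it is a multiple of $E^{3/2}$ in the absence of a field.

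The proofs start from the Lichnerowicz formula $D_A^2=\pi_A^2-\sigma\cdot B$.
It is classical that a zero mode therefore satisfies $\la\psi,\sigma\cdot B\psi\ra=\|\pi_A\psi\|^2>0$, see~\cite{FLL}.
We read this as a monotonicity: when $A$ is moved in the direction $\curl A$, the gradient of the Chern--Simons functional, all eigenvalues cross zero with the same sign.
Directions that depend on the configuration were used before in~\cite{HK,EH}.
Ours has to be cut off in space and in frequency before it is compatible with the Gaussian measure.
The resulting errors are absorbed because the random field itself improves Hardy's inequality at large distances.
We then extend the spectral averaging method, see~\cite{CH}, to perturbations that are positive only modulo the equation.
This requires the perturbation to be small in a scale invariant sense, but no information on the spectrum of $D_A$.
For the lower bound we insert a concentrated zero mode of Loss--Yau~\cite{LY} into a typical field.

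We do not estimate the dependence of the constants on $W$.
One expects them to be exponentially small for weak disorder, which would explain why numerics see a transition.
Energies away from the node are not treated, nor is the vector potential with a single random component that is also considered in~\cite{SDB}.

Section~\ref{sec:prelim} collects the facts on $D_A$ and on Gaussian measures that we need.
In Section~\ref{sec:direction} we construct the monotone direction.
The two theorems are then derived in Section~\ref{sec:bounds} from a spectral averaging lemma, whose proof occupies the last section.

\section{Preliminaries}\label{sec:prelim}

Scalar products are linear in the second argument, and $\|\cdot\|$ is the norm of $L^2(\R^3)$.
We write $\la x\ra=(1+|x|^2)^{1/2}$ and $Q_z=Q+z$ for $z\in\Z^3$.
Unless stated otherwise, constants depend only on $M$.

\subsection{}
Let $\cX$ be the separable Banach space of real $C^1$ vector fields with $|A|+|\nabla A|=o(|x|)$ at infinity, normed by $\sup\la x\ra^{-1}(|A|+|\nabla A|)$.
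Let $A\in\cX$.
If $\psi$ and $D_A\psi$ are in $L^2$, then $\psi\in H^1_{loc}$, and cutting off and mollifying approximates $\psi$ in the graph norm.
Hence $D_A$ is self-adjoint with core $C_c^\infty$.
As the core does not depend on $A$, the map $A\mapsto D_A$ is continuous in the strong resolvent sense, and the spectral projections are Borel functions of $A$.

For $u\in C_c^\infty(\R^3,\C^2)$ the Lichnerowicz formula reads
\begin{equation}\label{Lich}
 \la u,\sigma\cdot B\,u\ra=\|\pi_Au\|^2-\|D_Au\|^2 .
\end{equation}
The diamagnetic inequality $|\nabla|u||\le|\pi_Au|$ and Hardy's inequality give
\begin{equation}\label{Hardy}
 \|\pi_Au\|^2\ge\frac14\int\frac{|u|^2}{|x|^2}.
\end{equation}

If $\psi$ is in the range of $\one_{[-1,1]}(D_A)$, then so is $D_A\psi$.
Applying the interior elliptic estimate twice, we get $\|\psi\|_{H^2(Q)}\le C(1+\|A\|_{C^1(3Q)})^2\|\psi\|$.
The embedding $H^2(Q)\subset L^2(Q)$ is Hilbert--Schmidt, and so
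\begin{equation}\label{finite}
 \tr\big(\one_Q\one_{[-1,1]}(D_A)\one_Q\big)\le C\big(1+\|A\|_{C^1(3Q)}\big)^4 .
\end{equation}

\subsection{}
If $R$ is a centered stationary Gaussian field, then the embedding $W^{1,s}(Q)\subset C^0(Q)$ and the equivalence of Gaussian moments show that
\begin{equation}\label{sup}
 \E\sup_{Q_z}|R|^s\le C_s\big(\E|R(0)|^2+\E|\nabla R(0)|^2\big)^{s/2},\qquad s>3 .
\end{equation}
By~\eqref{H} this applies to $A$ and to $\nabla A$.
Hence the law $\PP$ of $A$ is a Gaussian measure on $\cX$, and $\nu([-1,1])<\infty$ by~\eqref{finite}.

The Cameron--Martin space $\cH$ of $\PP$ consists of the real fields
\[
 y(x)=\int e^{ik\cdot x}\tilde y(k)\dd k
 \qquad\text{with}\qquad
 \|y\|_\cH^2=\int\la\tilde y,M^{-1}\tilde y\ra\dd k<\infty .
\]
It contains every real $L^2$ field whose Fourier transform has compact support.
By the Cauchy--Schwarz inequality, $\|y\|_{C^1(\R^3)}\le C\|y\|_\cH$.
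A bounded linear map $T\colon\cX\to\cH$ restricts to a Hilbert--Schmidt operator on $\cH$, with $\|T\|_\HS^2=\E\|TA\|_\cH^2$.

\subsection{}
We shall use the affine case of Ramer's change of variables formula, see~\cite{Ra} and~\cite[Chapter~6]{Bo}.
Let $T$ be a Hilbert--Schmidt operator on $\cH$ with $\|T\|_\HS\le\frac12$, extended to a measurable linear map from $\cX$ to $\cH$, and let $y\in\cH$.
Then, for every Borel function $F\ge0$ on $\cX$,
\begin{equation}\label{Ramer}
 \E F(A)=\E\big[F(A+TA+y)\,\Lambda\big],\qquad
 \Lambda={\det}_2(1+T)\exp\Big(-\xi_T-\xi_y-\tfrac12\|TA+y\|_\cH^2\Big).
\end{equation}
The Carleman determinant satisfies $|\log\det_2(1+T)|\le\|T\|_\HS^2$.
The random variables $\xi_T$ and $\xi_y$ are the Gaussian divergences of $A\mapsto TA$ and of $y$, and they depend linearly on $T$ and $y$.
The variable $\xi_T$ lies in the second Wiener chaos and $\E\xi_T^2\le2\|T\|^2_\HS$.
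By hypercontractivity, $\E e^{2|\xi_T|}\le2$ when $\|T\|_\HS$ is below an absolute constant.

\section{The Monotone Direction}\label{sec:direction}

In this section $n$ and $\ell$ are powers of two with $\ell\ge n\ge n_0$.
The number $n_0$ depends only on $M$ and will be enlarged finitely many times.
We put
\[
 \rho=\rho_n(x)=n+|x|,\qquad b=2p+2,\qquad N=8b+36 .
\]

\subsection{}
Fix a Schwartz function $\vartheta\ge0$ that is positive on the closed unit ball and whose Fourier transform is supported in the unit ball.
Let
\[
 w_n(x)=\sum_{\ell\ge n}\Big(\frac n\ell\Big)^b\vartheta\Big(\frac x\ell\Big),\qquad \chi=\sqrt{w_n},
\]
where $\vartheta$ is normalized so that $w_n\le1$.
For a Schwartz function $\vartheta'$ and $a>0$ one has
\begin{equation}\label{dyadic}
 \sum_{\ell\ge n}(n/\ell)^a\,(1+|x|/\ell)\,|\vartheta'(x/\ell)|\le C(n/\rho)^a ,
\end{equation}
with $C$ depending on $a$ and $\vartheta'$.
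Keeping only the first term with $\ell\ge|x|$ gives a lower bound for $w_n$ of the same form. Thus
\begin{equation}\label{w}
 c\,(n/\rho)^b\le w_n\le C(n/\rho)^b,\qquad |\nabla\chi|\le C\chi/\rho .
\end{equation}

Let $K_\ell=K(\ell^{-3})$.
Let $P_\ell$ be a smooth even Fourier multiplier with values in $[0,1]$, equal to $1$ for $|k|\le K_\ell$ and to $0$ for $|k|\ge K_\ell+1$.
Our direction is the following approximation of $w_nB$:
\begin{equation}\label{T}
 T_nA=\sum_{\ell\ge n}\Big(\frac n\ell\Big)^b\vartheta\Big(\frac{\cdot}{\ell}\Big)\,P_\ell B .
\end{equation}
The field $\vartheta(\cdot/\ell)P_\ell B$ is in $L^2$ and has frequencies in $|k|\le K_\ell+2$, where $M\ge\ell^{-3p}$.
Hence it depends boundedly on $A\in\cX$ as an element of $\cH$, and
\[
 \E\big\|\vartheta(\cdot/\ell)P_\ell B\big\|_\cH^2\le C\ell^{3p}\,\E\big\|\vartheta(\cdot/\ell)P_\ell B\big\|^2\le C\ell^{3p+3}\le C\ell^{2b-2}.
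\]
It follows that~\eqref{T} converges absolutely in $\cH$ for all $A$ in a linear subspace of full measure which contains $\cH$.
From now on we work in this subspace. We have
\begin{equation}\label{HS}
 \|T_n\|_\HS\le Cn^{b-1}.
\end{equation}

\subsection{}
We measure the size of $A$ by the seminorm
\[
 [A]_n=\max\Big\{\sup_x\frac{|A|+|B|}{\rho_n^{1/4}},\ \
 \sup_{\ell\ge n}\sup_x\frac{\ell^3|B-P_\ell B|}{\ell+|x|},\ \
 n^{-b}\|T_nA\|_\cH\Big\}.
\]
For $y\in\cH$, the Cauchy--Schwarz inequality and~\eqref{H} give $|\curl y-P_\ell\curl y|\le\ell^{-3}\|y\|_\cH$.
Together with~\eqref{HS} this shows that
\begin{equation}\label{CM}
 [y]_n\le C\|y\|_\cH .
\end{equation}
From~\eqref{dyadic} with $a=b+2$ and from~\eqref{w} we obtain
\begin{equation}\label{Tpoint}
 |T_nA-w_nB|\le C[A]_n\,w_n\,\rho^{-2},\qquad |T_nA|\le C[A]_n\,w_n\,\rho^{1/4}.
\end{equation}

We also need to know that the magnetic field is nowhere too weak.
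Fix smooth real fields $\Theta_1,\dots,\Theta_N$, compactly supported in the interior of $Q$, whose curls are linearly independent. Put
\[
 \fl_n(A)=\inf_{z\in\Z^3}\ \rho_n(z)^{1/4}\max_{i\le N}\Big|\int\Theta_i(x-z)\cdot B(x)\dd x\Big| .
\]
Integrating by parts, we see that
\begin{equation}\label{fl}
 |\fl_n(A+y)-\fl_n(A)|\le C\sup_x\rho_n^{1/4}|y| .
\end{equation}
For $\kappa>0$ let
\[
 G_n(\kappa)=\big\{A\colon\ [A]_n\le\kappa,\ \ \fl_n(A)\ge1/\kappa\big\}.
\]

\begin{lemma}\label{lem:prob}
Almost surely $[A]_n<\infty$, and $\PP\big(A\notin G_n(\frac12)\big)\le Cn^{-2b-6}$.
\end{lemma}

\begin{proof}
By~\eqref{H} and~\eqref{sup}, the suprema over $Q_z$ of $|A|+|B|$ and of $\ell^3|B-P_\ell B|$ have $N$-th moments bounded uniformly in $z$ and $\ell$.
Using also~\eqref{HS} and the equivalence of Gaussian moments, we find
\[
 \E[A]_n^N\le C\sum_z\rho_n(z)^{-N/4}+C\sum_{\ell\ge n}\sum_z(\ell+|z|)^{-N}+Cn^{-N}\le Cn^{3-N/4}.
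\]
Since $M>0$, the $N$ integrals $\int\curl\Theta_i(x-z)\cdot A(x)\dd x$ form a nondegenerate Gaussian vector, whose law does not depend on $z$.
The probability that all of them are smaller in modulus than $2\rho_n(z)^{-1/4}$ is at most $C\rho_n(z)^{-N/4}$.
The sum over $z$ is again at most $Cn^{3-N/4}$, and $3-N/4=-2b-6$.
\end{proof}

\subsection{}
On the good set the magnetic Laplacian satisfies a bound which at infinity is much stronger than~\eqref{Hardy}.

\begin{lemma}\label{lem:mag}
There is $c_0>0$ such that for $A\in G_n(2)$, $z\in\Z^3$ and smooth $u$,
\[
 \int_{Q_z}|\pi_Au|^2\ge c_0\int_{Q_z}\frac{|u|^2}{\rho}.
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is scalar, that $\int_{Q_z}|u|^2=1$, and that $e=\int_{Q_z}|\pi_Au|^2\le1$.
A direct computation gives
\[
 B|u|^2=\im\big(\overline{\pi_Au}\times\pi_Au\big)-\curl\re\big(\bar u\,\pi_Au\big).
\]
Testing with $\Theta=\Theta_i(\cdot-z)$, we get $|\int\Theta\cdot B|u|^2|\le C\sqrt e$.
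By the Poincar\'e and diamagnetic inequalities,
\[
 \int_{Q_z}\big||u|^2-1\big|\le C\int_{Q_z}\big|\nabla|u|^2\big|\le C\sqrt e .
\]
Therefore $|\int\Theta\cdot B|\le C(1+\sup_{Q_z}|B|)\sqrt e\le C\rho(z)^{1/4}\sqrt e$.
For some $i$ the left hand side is at least $\frac12\rho(z)^{-1/4}$.
Hence $e\ge c/\rho(z)$, and $\rho$ is comparable to $\rho(z)$ on $Q_z$.
\end{proof}

We can now state the monotonicity.
For the lower bound we allow an additional field $Y$, which may be arbitrarily large in the unit ball.
For $\lambda\ge1$ put
\[
 v_\lambda(x)=\frac{\chi(x)}{3\,(|x|+\lambda^{-1})}.
\]

\begin{prop}\label{prop:mono}
Let $A\in G_n(2)$, and let $Y\in\cH$ satisfy $|Y|\le1/\rho$ for $|x|\ge1$.
Put $h=T_nA+w_n\curl Y$.
Then, for all $\lambda\ge1$ and all $\psi$ in the domain of $D_{A+Y}$,
\[
 \la\psi,\sigma\cdot h\,\psi\ra\ge\|v_\lambda\psi\|^2-2\|\chi D_{A+Y}\psi\|^2 .
\]
\end{prop}

\begin{proof}
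As $h$, $v_\lambda$ and $\chi$ are bounded, we may take $\psi\in C_c^\infty$.
Write $A'=A+Y$ and $u=\chi\psi$.
By~\eqref{Tpoint}, $|h-w_n\curl A'|\le Cw_n\rho^{-2}$.
Moreover $D_{A'}u=\chi D_{A'}\psi-i(\sigma\cdot\nabla\chi)\psi$.
Hence~\eqref{Lich} and~\eqref{w} give
\begin{equation}\label{loc}
 \la\psi,\sigma\cdot h\,\psi\ra\ge\|\pi_{A'}u\|^2-2\|\chi D_{A'}\psi\|^2-C_1\int\frac{|u|^2}{\rho^2},
\end{equation}
where $C_1$ does not depend on $n$ or $Y$.

A cube $Q_z$ that meets $\{|x|\ge3\}$ does not meet the unit ball.
On such a cube Lemma~\ref{lem:mag} yields, for $n_0$ large,
\[
 \int_{Q_z}|\pi_{A'}u|^2\ge\frac12\int_{Q_z}|\pi_Au|^2-\int_{Q_z}|Y|^2|u|^2\ge\frac{c_0}4\int_{Q_z}\frac{|u|^2}\rho .
\]
We sum over these cubes and take the mean of the result and~\eqref{Hardy}:
\[
 \|\pi_{A'}u\|^2\ge\frac18\int\frac{|u|^2}{|x|^2}+\frac{c_0}8\int_{|x|\ge3}\frac{|u|^2}{\rho}.
\]
For $n_0$ large we have $C_1\rho^{-2}\le c_0/(8\rho)$ everywhere, and $C_1\rho^{-2}\le1/(72|x|^2)$ for $|x|\le3$.
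So the last term in~\eqref{loc} is absorbed, and what remains of the positive terms is at least $\int|u|^2/(9|x|^2)\ge\|v_\lambda\psi\|^2$.
\end{proof}

\section{Bounds on the density of states}\label{sec:bounds}

\subsection{}
Moving the vector potential by $th$ replaces the operator $D$ by $D-t\,\sigma\cdot h$.
The next lemma describes the average over $t$ of the spectral measures. Its proof is postponed to Section~\ref{sec:lemma}.

\begin{lemma}\label{lem:avg}
Let $D$ be a self-adjoint operator on $L^2(\R^3,\C^2)$, let $h$ be a bounded real vector field, let $v>0$ and $0<\chi\le1$ be bounded functions, and let $r>0$.
Assume that
\begin{gather}
 \la\psi,\sigma\cdot h\,\psi\ra\ge\|v\psi\|^2-2\|\chi D\psi\|^2\quad\text{for all $\psi$ in the domain of $D$},\label{A1}\\
 r\,\chi\,|h|\le v/4 .\label{A2}
\end{gather}
For $f$ with $f/v\in L^2$ define the measure
\[
 \mu_f(I)=\int_{-r/2}^{r/2}\la f,\one_I(D-t\,\sigma\cdot h)f\ra\dd t .
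\]
\begin{enumerate}
\item[(i)] With an absolute constant $C$, for all $\eps>0$,
\[
 \mu_f([-\eps,\eps])\le C\eps\,\big(\|f/v\|^2+r^2\|f\|^2\big).
\]
\item[(ii)] For every $\kappa\ge1$ there are $\theta,c>0$, depending only on $\kappa$, with the following property.
If $\varphi$ is in the domain of $D$, $\varphi/v\in L^2$, and
\[
 \|v\varphi\|=1,\qquad \big\||h|\varphi/v\big\|\le\kappa,\qquad r\|v\|_\infty\le\kappa,\qquad \|v^{-1}D\varphi\|\le\theta r,
\]
then $f=v^2\varphi$ satisfies $\liminf_{\eps\to0}\eps^{-1}\mu_f([-\eps,\eps])\ge c$.
\end{enumerate}
\end{lemma}

In our applications $v/\chi$ behaves like $1/|x|$, so that~\eqref{A2} is a scale invariant smallness condition on $rh$.
Below we write $\Pi_\eps(A)=\one_{[-\eps,\eps]}(D_A)$, with $0<\eps\le1$.

\subsection{}
We first prove Theorem~\ref{thm:upper}.
Put $\alpha=1+\sup_{3Q}|A|$.
We claim that for every $f\in L^2$ supported in $3Q$, the function $F(A)=\la f,\Pi_\eps(A)f\ra$ satisfies
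\begin{equation}\label{vector}
 \E\big[\alpha^4F(A)\big]\le C\eps\|f\|^2 .
\end{equation}

Let $r_n=n^{-b-1}$ and $\Phi_tA=A+tT_nA$ for $|t|\le r_n/2$.
Define
\[
 Z_n=G_n(1)\setminus G_{n/2}(1),\qquad S_n=G_n(2)\setminus G_{n/2}(\tfrac12)\qquad\text{for }n>n_0,
\]
and $Z_{n_0}=G_{n_0}(1)$, $S_{n_0}=G_{n_0}(2)$.
By Lemma~\ref{lem:prob} the sets $Z_n$ cover $\cX$ up to a null set, and $\PP(S_n)\le Cn^{-2b-6}$.

Suppose that $[A]_n<\infty$, and let $m\in\{n/2,n\}$ with $m\ge n_0$.
By~\eqref{CM}, \eqref{Tpoint} and~\eqref{fl},
\[
 [\Phi_tA-A]_m+|\fl_m(\Phi_tA)-\fl_m(A)|\le Cr_n\big(n^b+n^{1/2}\big)[A]_n\le\frac Cn\,[A]_n .
\]
Let $n_0$ be large and $\Phi_tA\in Z_n$.
The case $m=n$ shows first that $[A]_n\le2$, and then that $A\in G_n(2)$.
If $n>n_0$, the case $m=n/2$ shows that $A\notin G_{n/2}(\frac12)$, since otherwise $\Phi_tA\in G_{n/2}(1)$.
Thus, almost surely,
\begin{equation}\label{stable}
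 \one_{Z_n}(\Phi_tA)\le\one_{S_n}(A).
\end{equation}

For $A\in S_n$ we apply Lemma~\ref{lem:avg} with $D=D_A$, $h=T_nA$, $v=v_1$ and $r=r_n$.
Condition~\eqref{A1} is Proposition~\ref{prop:mono} with $Y=0$.
Condition~\eqref{A2} holds because $r_n(|x|+1)|T_nA|\le Cr_nn^{5/4}\le\frac1{12}$ by~\eqref{Tpoint} and~\eqref{w}.
On $3Q$ the function $v_1$ is bounded below uniformly in $n$. Hence
\[
 \int_{-r_n/2}^{r_n/2}F(\Phi_tA)\dd t\le C\eps\|f\|^2\qquad\text{for }A\in S_n .
\]

By~\eqref{HS}, $r_n\|T_n\|_\HS\le Cn^{-2}$.
So~\eqref{Ramer} applies to $tT_n$ with $y=0$.
The densities are bounded by $2\exp(r_n|\xi_{T_n}|)$, whose second moment is bounded uniformly in $n$.
We apply~\eqref{Ramer} to $\one_{Z_n}F$, average over $t$, and use~\eqref{stable} and the Cauchy--Schwarz inequality:
\[
 \E[\one_{Z_n}F]\le\frac2{r_n}\,\E\Big[\one_{S_n}e^{r_n|\xi_{T_n}|}\int_{-r_n/2}^{r_n/2}F(\Phi_tA)\dd t\Big]
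 \le\frac{C\eps\|f\|^2}{r_n}\,\PP(S_n)^{1/2}\le\frac{C\eps\|f\|^2}{n^{2}}.
\]
On $Z_n$ we have $\alpha^4\le Cn$. Summing over the powers of two proves~\eqref{vector}.

It remains to pass from single vectors to the trace.
Let $\zeta\in C_c^\infty(3Q)$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q$, and let $(\psi_j)$ be an orthonormal basis of the range of $\Pi=\Pi_\eps(A)$.
We have
\[
 \|\nabla(\zeta\psi_j)\|=\|\sigma\cdot\nabla(\zeta\psi_j)\|\le\|\zeta D_A\psi_j\|+C\alpha\|\one_{3Q}\psi_j\| ,
\]
and $\sum_j\|\zeta D_A\psi_j\|^2=\tr(\zeta D_A^2\Pi\zeta)\le\tr(\zeta\Pi\zeta)$.
Therefore
\[
 \sum_j\|\zeta\psi_j\|_{H^1}^2\le C\alpha^2\tr(\one_{3Q}\Pi\one_{3Q}).
\]
Now use the inequality $\|u\|^2\le L^{-2}\|u\|_{H^1}^2+L^4\|(1-\Delta)^{-1}u\|^2$ with $u=\zeta\psi_j$, taking for $L$ a large multiple of $\alpha$. We obtain
\[
 \tr(\one_Q\Pi\one_Q)\le\frac1{54}\tr(\one_{3Q}\Pi\one_{3Q})+C\alpha^4\sum_k\la f_k,\Pi f_k\ra .
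\]
Here $f_k=\zeta(1-\Delta)^{-1}e_k$, for a fixed orthonormal basis $(e_k)$ of $L^2$.
These spinors are supported in $3Q$, and $\sum_k\|f_k\|^2<\infty$.
Since $3Q$ consists of $27$ unit cubes, stationarity and~\eqref{vector} give
\[
 \nu([-\eps,\eps])\le\tfrac12\,\nu([-\eps,\eps])+C\eps .
\]
The left hand side is finite, and Theorem~\ref{thm:upper} follows.

\subsection{}
We turn to Theorem~\ref{thm:lower}.
Fix $n\ge n_0$ with $\PP(G_n(2))>0$.
In this subsection constants may depend on $n$, but not on $A\in G_n(2)$ or on the large parameter $\lambda$.

The zero mode of Loss--Yau~\cite{LY} is
\[
 \psi_0(x)=\frac{(1+i\sigma\cdot x)\,\phi_0}{(1+|x|^2)^{3/2}},\qquad
 A_0(x)=\frac3{1+|x|^2}\,\frac{\la\psi_0,\sigma\psi_0\ra_{\C^2}}{|\psi_0|^2},
\]
where $\phi_0\in\C^2$ is a unit vector. It satisfies
\[
 D_{A_0}\psi_0=0,\qquad |\psi_0|=\la x\ra^{-2},\qquad |A_0|=3\la x\ra^{-2},\qquad |\nabla A_0|\le C\la x\ra^{-3}.
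\]
Let $\eta$ be a smooth cutoff supported in the unit ball and equal to $1$ for $|x|\le\frac12$. Put
\[
 Y^0(x)=\eta(x)\,\lambda A_0(\lambda x),\qquad
 \varphi(x)=c_\lambda\,\eta(2x)\,\lambda^{1/2}\psi_0(\lambda x),
\]
where $c_\lambda>0$ is determined by $\|v_\lambda\varphi\|=1$.
Write $s=1+\lambda|x|$.
On the unit ball $v_\lambda$ is comparable to $\lambda/s$.
Hence $c_\lambda$ is comparable to $1$, and $|\varphi|\le C\lambda^{1/2}s^{-2}$.

The field $Y^0$ need not lie in $\cH$.
By a frequency cutoff we can, however, find a real Schwartz field $Y$ whose Fourier transform has compact support and for which
\[
 |Y-Y^0|+|\nabla(Y-Y^0)|\le\rho^{-2}.
\]
Then $Y$ and $y=w_n\curl Y$ lie in $\cH$, because the Fourier transform of $w_n$ has compact support as well.
Moreover $|Y|\le1/\rho$ for $|x|\ge1$.

For $A\in G_n(2)$ we verify the hypotheses of Lemma~\ref{lem:avg}(ii) with
\[
 D=D_{A+Y},\qquad h=T_nA+y,\qquad v=v_\lambda .
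\]
Condition~\eqref{A1} is Proposition~\ref{prop:mono}.
By~\eqref{Tpoint},
\[
 |h|\le C\la x\ra^{-1}+C\lambda^2s^{-3}\,\one_{\{|x|\le1\}} .
\]
Thus $(|x|+\lambda^{-1})|h|\le C\lambda$.
So~\eqref{A2} holds with $r=c_1/\lambda$ for a suitable $c_1>0$, and then $r\|v\|_\infty\le c_1$. Next,
\[
 \big\||h|\varphi/v\big\|^2\le C\int_{|x|\le1}\big(\lambda^{-1}s^{-2}+\lambda^3s^{-8}\big)\dd x\le C .
\]
This fixes $\kappa$, and with it $\theta$, independently of $\lambda$.

On the support of $\varphi$ we have $Y^0=\lambda A_0(\lambda x)$ and $|A|+|Y-Y^0|\le C$.
Since $\psi_0$ is a zero mode, only these bounded terms and the gradient of the cutoff contribute to $D\varphi$.
Hence $|D\varphi|\le C\lambda^{1/2}s^{-2}$, and
\[
 \|v^{-1}D\varphi\|^2\le C\lambda^{-1}\int_{|x|\le1}s^{-2}\dd x\le C\lambda^{-3}.
\]
We now fix $\lambda$ so large that this is at most $(\theta r)^2$, and that $r\|T_n\|_\HS\le1$.

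The spinor $f=v^2\varphi$ does not depend on $A$ and is supported in $Q$.
Let $F_\eps(A)=\la f,\Pi_\eps(A)f\ra$ and $\Psi_tA=A+Y+t(T_nA+y)$.
Lemma~\ref{lem:avg}(ii) shows that
\begin{equation}\label{pointwise}
 \liminf_{\eps\to0}\ \frac1\eps\int_{-r/2}^{r/2}F_\eps(\Psi_tA)\dd t\ge c\qquad\text{for every }A\in G_n(2).
\end{equation}
By~\eqref{Ramer}, $\E F_\eps(A)=\E[F_\eps(\Psi_tA)\Lambda_t]$ for $|t|\le r/2$, where
\[
 \Lambda_t={\det}_2(1+tT_n)\exp\Big(-t\xi_{T_n}-\xi_Y-t\xi_y-\tfrac12\|Y+t(T_nA+y)\|_\cH^2\Big).
\]
This formula shows that $\Lambda_*=\inf_{|t|\le r/2}\Lambda_t$ is almost surely positive.
Since $f$ is supported in $Q$, we also have $\E F_\eps(A)\le\|f\|^2\,\nu([-\eps,\eps])$.
Integration over $t$ gives
\[
 r\,\|f\|^2\,\nu([-\eps,\eps])\ge\E\Big[\one_{G_n(2)}\,\Lambda_*\int_{-r/2}^{r/2}F_\eps(\Psi_tA)\dd t\Big].
\]
By~\eqref{pointwise} and Fatou's lemma, $\liminf_{\eps\to0}\eps^{-1}\nu([-\eps,\eps])>0$.
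As $\nu([-\eps,\eps])$ is nondecreasing in $\eps$, this proves Theorem~\ref{thm:lower}.

\begin{rmk}
The measure $\nu$ is invariant under gauge transformations, so it depends only on the law of $B$.
In particular, both theorems hold for the divergence free Gaussian field with spectral density $m(k)(1-k\otimes k/|k|^2)$, whenever the scalar function $m$ is continuous, positive and even, and satisfies~\eqref{H}.
\end{rmk}

\section{Proof of Lemma~\ref{lem:avg}}\label{sec:lemma}

If $\sigma\cdot h$ were nonnegative, the resolvent would be a Herglotz function of the coupling constant $t$ in the whole upper half plane.
We show that~\eqref{A1} and~\eqref{A2} give nearly the same in a half disc of radius $r$.
The boundary values are then estimated by means of the Poisson kernel.

\begin{proof}
Write $U=\sigma\cdot h$, so that $|U\psi|=|h||\psi|$ pointwise.
Let $\Delta_R=\{t\in\C\colon|t|<R,\ \im t>0\}$, and put $\tau=\im t$.
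Until the end of Step~1 we assume that $0<\eps\le1/(12r)$.

\medskip
\textbf{\underline{Step 1:}} We construct a nonnegative harmonic function.
Let $t\in\overline{\Delta_r}$, let $\psi$ be in the domain of $D$, and suppose that
\[
 (D-tU-i\eps)\psi=f .
\]
Then $D\psi=f+i\eps\psi+tU\psi$, and~\eqref{A2} gives
\[
 2\|\chi D\psi\|^2\le6\|f\|^2+6\eps^2\|\psi\|^2+\tfrac38\|v\psi\|^2 .
\]
The last term is absorbed by the positive term in~\eqref{A1}.
Since $\im\la f,\psi\ra=\tau\la\psi,U\psi\ra+\eps\|\psi\|^2$ and $6\tau\eps\le\frac12$, we arrive at
\begin{equation}\label{key}
 \im\la f,\psi\ra+6\tau\|f\|^2\ge\frac\tau2\|v\psi\|^2+\frac\eps2\|\psi\|^2 .
\end{equation}
In particular $\|\psi\|\le C(\eps,r)\|f\|$, uniformly in $t\in\overline{\Delta_r}$.
The operator $D-tU-i\eps$ is invertible for $t=0$.
By the method of continuity it is invertible on all of $\overline{\Delta_r}$, and hence on a neighborhood of this set.

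Now fix $f$ with $f/v\in L^2$, let $\psi_t=(D-tU-i\eps)^{-1}f$, and define
\[
 u(t)=\im\la f,\psi_t\ra+6\tau\|f\|^2 .
\]
This function is harmonic near $\overline{\Delta_r}$, and by~\eqref{key}
\begin{equation}\label{ulow}
 u(t)\ge\frac\tau2\|v\psi_t\|^2\ge0\qquad\text{on }\overline{\Delta_r}.
\end{equation}
For $\tau>0$ it follows that
\[
 u(t)\le\|f/v\|\,\|v\psi_t\|+6\tau\|f\|^2\le\frac12u(t)+\frac1\tau\|f/v\|^2+6\tau\|f\|^2 .
\]
Therefore
\begin{equation}\label{uup}
 u(t)\le\frac{\Gamma}{\tau},\qquad \Gamma=2\|f/v\|^2+12r^2\|f\|^2 .
\end{equation}
For real $t$ the operator $D-tU$ is self-adjoint, and the spectral theorem gives
\begin{equation}\label{Poisson}
 \int_{-r/2}^{r/2}u(t)\dd t=\int_\R\frac{\eps}{E^2+\eps^2}\dd\mu_f(E).
\end{equation}

\medskip
\textbf{\underline{Step 2:}} We prove (i).
The Poisson kernel of $\Delta_r$ with pole at $ir/2$ is at least $c/r$ on the segment $[-r/2,r/2]$.
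As $u\ge0$, the left hand side of~\eqref{Poisson} is at most $Cr\,u(ir/2)\le C\Gamma$.
Hence
\begin{equation}\label{lin}
 \mu_f([-\eps,\eps])\le C\Gamma\eps
\end{equation}
for $\eps\le1/(12r)$.
For larger $\eps$ the same holds because $\mu_f(\R)=r\|f\|^2\le\Gamma\eps$.

\medskip
\textbf{\underline{Step 3:}} We prove (ii).
Now $f=v^2\varphi$, so that $\la\varphi,f\ra=\|f/v\|=1$ and $\Gamma\le2+12\kappa^2$.
Let $0<\theta\le\frac14$ and $\tau=\theta r$.
Take $\eps\le1/(12r)$ so small that $\eps\|\varphi/v\|\le\tau$. Then
\[
 1=\la\varphi,f\ra=\big\la(D+i\tau U+i\eps)\varphi,\psi_{i\tau}\big\ra
 \le(\theta r+\tau\kappa+\tau)\,\|v\psi_{i\tau}\|\le3\kappa\tau\,\|v\psi_{i\tau}\| .
\]
By~\eqref{ulow} we conclude that $u(i\tau)\ge1/(18\kappa^2\tau)$.

We compare this with the Poisson representation of $u(i\tau)$ in $\Delta_{r/2}$.
On the diameter the kernel is bounded by that of the half plane, hence by $1/(\pi\tau)$.
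The kernel on the arc $t=\frac r2e^{i\omega}$ is obtained from that of the disc by odd reflection, and it is at most $C(\tau/r)\sin\omega$ with respect to $\dd\omega$.
On this arc $u\le2\Gamma/(r\sin\omega)$ by~\eqref{uup}. Thus
\[
 \frac1{18\kappa^2\tau}\le\frac1{\pi\tau}\int_{-r/2}^{r/2}u(t)\dd t+\frac{C\Gamma\tau}{r^2}.
\]
Choose $\theta=\theta(\kappa)$ so that $C(2+12\kappa^2)\theta^2\le1/(36\kappa^2)$.
In view of~\eqref{Poisson}, for all sufficiently small $\eps$,
\[
 \int_\R\frac{\eps}{E^2+\eps^2}\dd\mu_f(E)\ge\frac{\pi}{36\kappa^2}.
\]
By~\eqref{lin} and a dyadic decomposition, the set $\{|E|>L\eps\}$ contributes at most $C\Gamma/L$ to this integral.
For a suitable $L=L(\kappa)$ this is at most half of the right hand side.
On the remaining set the integrand is at most $1/\eps$, and so
\[
 \mu_f([-L\eps,L\eps])\ge\frac{\pi\eps}{72\kappa^2}
\]
for all sufficiently small $\eps$. This is the assertion, with $c=\pi/(72\kappa^2L)$.
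\end{proof}

\end{document}
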